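\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathrsfs,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\spec}{\operatorname{sp}}

\begin{document}

\title{On Brown measures of free sums and free compressions.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the Brown measure of the sum of two arbitrary $*$-free non-scalar operators, and of the compression of an arbitrary non-scalar operator by a free projection. Outside an explicit list of degenerate cases, the measure consists of finitely many atoms and a density. The density is real-analytic and strictly positive on a non-empty open set and vanishes elsewhere, and we give equations for both the set and the density. Conversely, in the degenerate cases the Brown measure is singular.
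\end{abstract}
\maketitle

\section{Introduction.}

This note concerns the Brown measure \cite{Br} of a sum $X_1+X_2$ of bounded $*$-free operators, with no assumption of normality or symmetry. Along with sums we treat compressions $tpX_1p$ by a free projection of trace $1/t$, which realize free convolution powers \cite{NS}.

For self-adjoint operators the structure of these measures is known. They have finitely many atoms \cite{BV} and no singular continuous part, by theorems of Belinschi \cite{Bel} for sums and of Belinschi and Bercovici \cite{BB} for powers.

The non-normal problem goes back to Haagerup and Larsen \cite{HL} and Biane and Lehner \cite{BL}. Equations for the density were derived heuristically in the physics literature (see Jarosz and Nowak \cite{JN}). Belinschi, \'Sniady and Speicher \cite{BSS} showed how to compute a regularization of the Brown measure. As far as we know, the regularization has been removed only when a summand is of a special kind: an imaginary multiple of a semicircular element \cite{HH}, an elliptic or triangular elliptic element \cite{Zh,BYZ}, or an $R$-diagonal element. In the last case, which is the closest to our work, Bercovici and Zhong \cite{BZ} obtained a real-analytic density on an explicit open set. Sums of two multiples of projections are studied in \cite{Zhou}. Compressions have been computed for $R$-diagonal operators \cite{COR,Ka}, and the support was studied for free unitary Brownian motion in \cite{DH}. Several of these papers allow unbounded operators, which we do not.

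We treat all non-scalar $X_j$. Call a sum \emph{degenerate} if both summands are normal and either their spectra lie on parallel lines or each spectrum has two points. Call a compression degenerate if $X_1$ is normal with spectrum on a line. In every other case we prove that the Brown measure is absolutely continuous apart from finitely many atoms. Its density lives on a non-empty open set, where it is real-analytic and strictly positive, and it is given by a system of at most six real equations (Theorem \ref{thm:main}). In particular, the boundary of that set carries no mass other than atoms. We locate the possible atoms but do not compute their masses. We also prove a converse: degenerate sums and compressions have singular Brown measure.

Our presentation follows Shlyakhtenko's realization \cite{Sh} of the $\eta$-convolution powers of \cite{ABFN} as $v^*Xv$. There $v^*av=\eta(a)$ and $E(vav^*)=a$, and $v$ is built from a vector $\xi\oplus1$ in which $\xi$ implements $\eta-\id$. Our argument resembles this construction in two places. First, sums and compressions both have the form $v^*Xv$, so one system of subordination equations governs them. Second, the derivative of a reciprocal Cauchy transform is itself a map $\id+\phi$ implemented by a vector $1+\xi$. This turns the quadratic form of the linearized system into a sum of squares. The new point is that these squares measure how far $X_1$ and $z-X_2$ are from satisfying a \emph{common} quadratic relation. The resulting estimates are uniform in the regularization.

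\subsection{Hermitization and the Brown measure.}

Let $(M,\tau)$ be a von Neumann algebra with a faithful normal tracial state. On $M_2(\C)\otimes M$ we use the expectation $E=\id\otimes\tau$, the normalized trace $\tr$ and its norm $\|\cdot\|_2$. The matrix units are $e_{ij}$. Let $V$ be the real vector space of matrices
\[
q=(\lambda,w):=\begin{pmatrix}w&\lambda\\ \bar\lambda&-w\end{pmatrix},\qquad\lambda\in\C,\ w\in\mathbb R,
\]
with inner product $\langle q,q'\rangle=\tr(qq')$. Since $qq'+q'q=2\langle q,q'\rangle$, the Euclidean norm $|q|$ is also the operator norm, and $q^{-1}=q/|q|^2$. We write $w(q)=w$, put $V^+=\{q:w(q)>0\}$, and call $q$ \emph{horizontal} if $w(q)=0$.

For $X\in M$ let $\X=e_{12}\otimes X+e_{21}\otimes X^*$. For $q=(\lambda,w)\in V^+$ put $a=\lambda-X$, $D=(aa^*+w^2)^{-1}$ and $D'=(a^*a+w^2)^{-1}$. Then $Da=aD'$ and
\begin{equation}\label{eq:R}
R_X(q):=(q-\X)^{-1}=\begin{pmatrix}wD&Da\\ a^*D&-wD'\end{pmatrix}.
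\end{equation}
As $\tau(D)=\tau(D')$, the function $G_X=E(R_X)$ is a real-analytic map from $V^+$ to $V^+$.

The Brown measure $\mu_X$ is the unique probability measure on the spectrum of $X$ such that $L(z):=\tau(\log|z-X|)=\int\log|z-\zeta|\,d\mu_X(\zeta)$ for all $z\in\C$ \cite{Br}. The functions $L_\eps(z)=\frac12\tau\log(|z-X|^2+\eps^2)$ decrease to $L$ as $\eps\downarrow0$, and $2\partial_{\bar z}L_\eps=G_X(z,\eps)_{12}$. Hence, as distributions,
\begin{equation}\label{eq:brown}
G_X(\cdot,\eps)_{12}\to2\partial_{\bar z}L,\qquad \tfrac1\pi\partial_zG_X(\cdot,\eps)_{12}\to\mu_X.
\end{equation}

\subsection{The vector $\xi$.}\label{sub:xi}

Let $X$ be non-scalar. Suppressing $X$ and $q\in V^+$ from the notation, set
\begin{gather*}
F=G^{-1},\qquad H=F-q,\qquad \xi=RF-1,\\
r=\|\xi\|_2^2,\qquad \phi(x)=E(\xi^*x\xi)\quad(x\in M_2(\C)).
\end{gather*}
Then $E(\xi)=0$, and therefore
\begin{equation}\label{eq:onePlusXi}
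F\,E(RxR)\,F=E\big((1+\xi)^*x(1+\xi)\big)=x+\phi(x).
\end{equation}

\begin{lem}\label{lem:basic}
(i) We have $r>0$, $\|R\|_2^2=(1+r)/|F|^2$ and $w(H)=r\,w(q)$.

(ii) The derivative of $H$ at $q$ is $\phi|_V$, and
\[
|H(q)-H(\tilde q)|\le\sqrt{r(q)r(\tilde q)}\,|q-\tilde q|.
\]

(iii) If $\tau(X)=0$ and $\sigma=\tau(X^*X)^{1/2}$, then
\[
\sqrt{|H|^2+\sigma^2}\le(|q|+\|X\|)\sqrt r,\qquad |H|\le\sigma^2/w(q),
\]
and both $|H|$ and $\|\xi\|$ tend to $0$ as $|q|\to\infty$ in $V^+$.
\end{lem}

\begin{proof}
By definition,
\begin{equation}\label{eq:xi}
(q-\X)\xi=H+\X,
\end{equation}
so $\xi\ne0$. Next, $1+r=\|RF\|_2^2=|F|^2\|R\|_2^2$. Since $R^2=\operatorname{diag}(D,D')$, we have $\|R\|_2^2=\tau(D)=w(G)/w(q)$. Thus $w(F)=|F|^2w(G)=(1+r)w(q)$, which proves (i).

With tildes denoting values at $\tilde q$, the resolvent identity gives
\[
F-\tilde F=F\,E\big(R(q-\tilde q)\tilde R\big)\tilde F=q-\tilde q+E\big(\xi^*(q-\tilde q)\tilde\xi\big).
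\]
This and the Cauchy--Schwarz inequality give (ii).

Taking $\|\cdot\|_2$ in \eqref{eq:xi} gives the first inequality of (iii), and also $(|q|-\|X\|)\sqrt r\le|H|+\sigma$. Applying $E$ gives $H=-E(\X\xi)$, so that $r\,w(q)\le|H|\le\sigma\sqrt r$. The second inequality follows. So does the convergence $r\to0$, $H\to0$ as $|q|\to\infty$. Finally $\|\xi\|\le\|R\|\,\|H+\X\|\to0$.
\end{proof}

\section{Sums and compressions as convolution powers.}

\subsection{Choice of the operator $v$.}\label{sub:v}

The expectation used in \cite{Sh} is not tracial, while Brown measures need a trace. We therefore use the following two tracial versions of $v$. In both, the $B_j$ are von Neumann subalgebras of $M$ and $X_j\in B_j$ is non-scalar.

\smallskip
(S) $B_1$ and $B_2$ are free. Let $\tilde M=M_2(M)$, let $B=B_1\oplus B_2$ sit on its diagonal, and put $X=X_1\oplus X_2$ and $v=\binom11$. Then $T=v^*Xv=X_1+X_2$. We set $\tau_T=\tau$, $I=\{1,2\}$, $1'=2$, $2'=1$ and $\theta=1$.

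\smallskip
(C) $B_1$ is free from a projection $p$ of trace $1/t$, where $t>1$. Let $\tilde M=M$, $B=B_1$, $X=X_1$ and $v=\sqrt t\,p$. Then $T=v^*Xv=tpX_1p$, regarded in $pMp$ with the trace $\tau_T=t\tau$. We set $I=\{1\}$, $1'=1$ and $\theta=t-1$.

\smallskip
In both cases, for $a=(a_j)\in\C^I\subset B$ and each $j\in I$,
\begin{equation}\label{eq:eta}
v^*av=a_j+\theta a_{j'}.
\end{equation}
The right side is the $j$-th coordinate of $\eta(a)$, where $\eta=\id+\psi$ and $\psi(a)_j=\theta a_{j'}$.

Let $\mathscr E=(\mathscr E_j)_{j\in I}$ be the trace-preserving conditional expectation of $\tilde M$ onto $B$. For $y$ in $M$ (respectively $pMp$) and $h\in B_j\subset B$,
\begin{equation}\label{eq:traces}
\tau_T(y)=\tau(\mathscr E_j(vyv^*)),\qquad \tau_T(v^*h^*v\,y)=C_0\,\tau(h^*\mathscr E_j(vyv^*)),
\end{equation}
where $C_0=1$ in case (S) and $C_0=t$ in case (C).

Put $\beta=vv^*-1$, and call an element of $B$ centered if each of its components has trace zero. Then \emph{$\mathscr E$ vanishes on every alternating product of centered elements of $B$ and copies of $\beta$ in which $\beta$ occurs.} In case (C) this is freeness. In case (S), $\beta$ is the flip matrix. A product with an odd number of flips is off-diagonal. If the number is even and positive, the $j$-th diagonal entry is an alternating product of centered elements of $B_1$ and $B_2$ with a factor from $B_{j'}$, and freeness applies again.

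\subsection{Subordination.}

We attach an index $j$ to the objects of \S\ref{sub:xi} for $X_j$. Given $q=(z,\eps)$ with $\eps\ge0$, a \emph{solution} means a family $\omega_j=(\lambda_j,w_j)\in V^+$ such that
\begin{equation}\label{eq:system}
\omega_j=q+\theta H_{j'}(\omega_{j'}),\qquad j\in I.
\end{equation}
From now on $R_j,H_j,\xi_j,r_j,\phi_j$ are evaluated at $\omega_j$. The value $F=F_j(\omega_j)$ does not depend on $j$, and
\begin{equation}\label{eq:F}
q=\omega_{j'}+\theta(\omega_j-F).
\end{equation}
Put $k=\theta\sqrt{r_1r_{1'}}$. Lemma \ref{lem:basic}(i) gives
\begin{equation}\label{eq:heights}
w_j=\eps+\theta r_{j'}w_{j'},\qquad\text{whence}\qquad\eps\le(1-k^2)w_j.
\end{equation}
So $k\le1$, and $k<1$ if $\eps>0$.

Adding scalars $c_j$ to the $X_j$ shifts $\lambda_j$ by $c_j$, shifts $T$ and $z$ by $c_j+\theta c_{j'}$, and leaves $R_j$, $F$, $\xi_j$ unchanged. We may therefore assume $\tau(X_j)=0$ whenever we use Lemma \ref{lem:basic}(iii).

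If $q$ moves with velocity $u$ and $y_j=\sqrt{r_j}\,\dot\omega_j$, the linearization of \eqref{eq:system} is
\begin{equation}\label{eq:linear}
(\mathscr Ly)_j:=y_j-k\,r_{j'}^{-1}\phi_{j'}(y_{j'})=\sqrt{r_j}\,u.
\end{equation}
For any $y\in V^I$ put $|y|^2=\sum_j|y_j|^2$. Expanding the squares and using $y_j^2=|y_j|^2$, we find
\begin{equation}\label{eq:Q}
Q(y):=\sum_j\langle y_j,(\mathscr Ly)_j\rangle=(1-k)|y|^2+\frac k2\sum_j\frac{\|y_j\xi_j-\xi_jy_{j'}\|_2^2}{r_j}.
\end{equation}
A similar normalization of the linearized equation is used for the Dyson equation in \cite{AEK}.

The next statement is a form of operator-valued subordination \cite{Bia,Vo,BMS,ABFN}. Its formulation with $v$ is due to Charlesworth and Jekel \cite{CJ}. We include a proof, which like theirs uses Haagerup's method \cite{Ha}.

\begin{prop}\label{prop:sub}
For $q\in V^+$ there is exactly one solution. It is real-analytic in $q$, and $\|\xi_j\|\to0$ as $|q|\to\infty$. Moreover
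\[
(\id\otimes\mathscr E_j)\big(vR_T(q)v^*\big)=R_j,\qquad G_T(q)=F^{-1}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:basic}, the right side of \eqref{eq:system} maps the compact convex set $\{|\omega_j-q|\le\varrho,\ w_j\ge\eps\}$ into itself when $\varrho$ is large. If $|q|$ is large, $\varrho=1$ will do. Brouwer's theorem gives a solution. For two solutions, Lemma \ref{lem:basic}(ii) gives $|\omega_j-\tilde\omega_j|\le k\tilde k|\omega_j-\tilde\omega_j|$, so they coincide. In particular $|\omega_j-q|\le1$ for large $|q|$, and hence $\|\xi_j\|\to0$. By \eqref{eq:Q}, $\mathscr L$ is invertible, so the implicit function theorem gives analyticity.

Tensor the objects of \S\ref{sub:v} with $M_2(\C)$, and regard $\xi=(\xi_j)$ and $H=(H_j)$ as elements of $M_2(\C)\otimes B$. Put $\zeta=(1+\xi)^{-1}\xi$. From $\omega_j-\X_j=F(1+\xi_j)^{-1}$ we get $-\X=H-F\zeta$. By \eqref{eq:eta} and \eqref{eq:system}, $q+v^*Hv=\omega_j+H_j=F$. Thus $q-v^*\X v=F(1-v^*\zeta v)$, and for large $|q|$,
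\[
vR_T(q)v^*F=vv^*(1-\zeta vv^*)^{-1}=(1+\beta)(1-\xi\beta)^{-1}(1+\xi).
\]
The last expression is the norm-convergent sum of all alternating words in $\xi$ and $\beta$. Its image under $\id\otimes\mathscr E_j$ is therefore $1+\xi_j=R_jF$. This proves the first formula for large $|q|$, and so on all of $V^+$ by analyticity. The second follows from \eqref{eq:traces}.
\end{proof}

\section{The Brown measure of $v^*Xv$.}

Throughout this section $T$ is not degenerate.

\subsection{The exceptional set.}

Let $m_j(\lambda)$ be the trace of the projection onto $\ker(\lambda-X_j)$. In case (C), put
\[
Z=Z_0=\{t\lambda:m_1(\lambda)\ge1-1/t\}.
\]
In case (S), put $Z=Z_0\cup Z_1\cup Z_2$, where:
\begin{itemize}
\item $Z_0=\{\lambda_1+\lambda_2:m_1(\lambda_1)+m_2(\lambda_2)\ge1\}$;
\item $Z_1$ is the set of $z$ for which $S_z=X_1\oplus(z-X_2)$ is normal with spectrum on a circle or a line;
\item $Z_2$ is the set of sums $c_1+c_2$ such that both $(X_j-c_j)^2$ are scalar.
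\end{itemize}
These sets do not change when $X_1$ and $X_2$ are exchanged.

\begin{lem}\label{lem:Z}
The set $Z$ is finite. In case (C), the operators $1,X_1,X_1^*$ are linearly independent. In case (S), if $z\notin Z$ and $S=S_z$, each of the families
\[
\{1,S,S^2\},\qquad\{1,S,S^*,SS^*\},\qquad\{1,S,S^*,S^*S\}
\]
is linearly independent.
\end{lem}

\begin{proof}
An eigenspace meets the closed span of finitely many other eigenspaces trivially, so $\sum_\lambda m_j(\lambda)\le1$. As $X_j$ is non-scalar, $\max_\lambda m_j(\lambda)<1$. The eigenvalues that enter $Z_0$ thus have $m_j$ bounded below by a positive number, and $Z_0$ is finite. A non-scalar $X_j$ has at most one center $c_j$, so $|Z_2|\le1$.

Suppose $Z_1\ne\emptyset$. Both $X_j$ are then normal, and one of them, say $X_2$, has at least three spectral points. Let $\Gamma$ be the unique circle or line containing $\spec X_2$. For $z\in Z_1$ we have $z-\spec X_1\subset\Gamma$. Since $T$ is not degenerate, $\Gamma$ is a circle. For distinct $a,b\in\spec X_1$ we get $Z_1\subset(a+\Gamma)\cap(b+\Gamma)$, so $|Z_1|\le2$.

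Given a linear relation among $1,S,S^*,SS^*$, its real or imaginary part is a non-trivial relation $\alpha SS^*+\bar bS+bS^*+c=0$ with $\alpha,c$ real. If $\alpha=0$, then $S$ is normal with spectrum on a line; this also settles case (C). If $\alpha\neq0$, then $S+b/\alpha$ is a multiple of a coisometry, hence of a unitary. In either case $z\in Z_1$. The family with $S^*S$ is treated in the same way. Finally, a relation among $1,S,S^2$ makes some $(S-c)^2$ scalar, and then $z=c+(z-c)\in Z_2$.
\end{proof}

\subsection{Estimates that are uniform in $\eps$.}

In this subsection $K$ is a compact set, and we consider all solutions with $z\in K$ and $0\le\eps\le1$. Constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $K$, $\theta$ and the $X_j$. For a given solution we number the indices so that $|\omega_1|\le|\omega_{1'}|$, and we write $N=|F|$.

\begin{prop}\label{prop:size}
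If $K\cap Z_0=\emptyset$, then
\[
N\gtrsim1,\quad|\omega_1|\lesssim1,\quad|\omega_{1'}|\lesssim N,\quad\sqrt{r_1}\asymp N,\quad\sqrt{r_{1'}}\asymp N^{-1}.
\]
Consequently $k\gtrsim1$ and $\eps\lesssim1-k$.
\end{prop}

\begin{proof}
If $|\omega_1|$ is large then so is $|\omega_{1'}|$, so $|H_{1'}|\le1$ and $|\omega_1|\le|q|+\theta$. Thus $|\omega_1|\lesssim1$. Put $N'=1+|\omega_{1'}|$. Lemma \ref{lem:basic}(iii) and $\omega_{1'}=q+\theta H_1$ give $\sqrt{r_1}\gtrsim N'$ and $\sqrt{r_{1'}}\gtrsim1/N'$. The reverse bounds follow from $k\le1$. By \eqref{eq:F}, $N'\asymp1+N$. In view of \eqref{eq:heights}, it remains only to prove $N\gtrsim1$.

Suppose that $F\to0$ along a sequence of solutions. Then $N'$ is bounded, and $\eps\le w_j\le w(F)\to0$. Passing to a subsequence, we may assume that $z,\lambda_j,r_j$ converge, and that $1+\xi_j$ converges weakly in $L^2$ to some $\chi_j$. We keep the same letters for the limits. From $(\omega_j-\X_j)(1+\xi_j)=F$ we get $\chi_j=P_j\chi_j$, where $P_j$ is the kernel projection of $(\lambda_j,0)-\X_j$. Since $\tr P_j=m_j(\lambda_j)$,
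\[
1=\tr(P_j\chi_j)\le\sqrt{m_j(\lambda_j)(1+r_j)}.
\]
In case (S), $r_1r_2\le1$ now gives $m_1(\lambda_1)+m_2(\lambda_2)\ge1$. In case (C), $r_1\le1/(t-1)$ gives $m_1(\lambda_1)\ge1-1/t$. By \eqref{eq:F}, $z=\lambda_{1'}+\theta\lambda_1\in Z_0$, a contradiction.
\end{proof}

The following estimate is the main step. It shows that $Q$ can degenerate only in one direction, and only at the rate $w_1^2$.

\begin{prop}\label{prop:coercive}
Assume $K\cap Z=\emptyset$. For $y\in V^I$ put $x=y_1$ and $\tilde x=Fy_{1'}F^{-1}\in V$. Then
\[
|x_{12}|+|\tilde x_{12}|+w_1|y|\lesssim\sqrt{Q(y)}.
\]
In particular $\mathscr L$ is invertible, even when $\eps=0$.
\end{prop}

\begin{proof}
Write $\delta=\sqrt{Q(y)}$, $x'=y_{1'}$ and $\mathsf c=(x'-x)F^{-1}$. Consider the polynomial
\begin{align*}
P(\Lambda)&=(\Lambda-\omega_1)\mathsf c(\Lambda-\omega_1)+\tilde x(\Lambda-\omega_1)-(\Lambda-\omega_1)x\\
&=\Lambda\mathsf c\Lambda+\mathsf a\Lambda+\Lambda\mathsf b+\mathsf d,
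\end{align*}
where
\begin{equation}\label{eq:coeff}
\mathsf a=\tilde x-\omega_1\mathsf c,\qquad\mathsf b=-x-\mathsf c\omega_1,\qquad\mathsf d=\omega_1\mathsf c\omega_1+\omega_1x-\tilde x\omega_1.
\end{equation}
By Proposition \ref{prop:size}, all four coefficients are $O(|y|)$.

Put $W_j=\omega_j-\X_j$, so that $\xi_j=W_j^{-1}F-1$. Then
\[
W_1(x\xi_1-\xi_1x')F^{-1}W_1=W_1x-\tilde xW_1+W_1\mathsf cW_1=P(\X_1).
\]
By \eqref{eq:Q} and Proposition \ref{prop:size}, $\|P(\X_1)\|_2\lesssim N^{-1}\sqrt{r_1}\,\delta\lesssim\delta$.

In case (S) the second square in \eqref{eq:Q} yields the same polynomial. Indeed $q-\X_2-\omega_1=W_2-F$, and so
\[
P(q-\X_2)=W_2\mathsf cW_2-W_2x'+FxF^{-1}W_2=-W_2(x'\xi_2-\xi_2x)F^{-1}W_2.
\]
Hence $\|P(q-\X_2)\|_2\lesssim N^2\cdot N^{-1}\sqrt{r_2}\,\delta\lesssim\delta$. Replacing $q$ by $(z,0)$ here causes an error $O(\eps|y|)$. This is $O(\delta)$, because $\eps^2\le\eps\lesssim1-k$.

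We have shown that $\|P(\mathbf S)\|_2\lesssim\delta$, where $S=S_z$ in case (S) and $S=X_1$ in case (C). The entries of $P(\mathbf S)$ are
\begin{align*}
P(\mathbf S)_{11}&=\mathsf c_{22}SS^*+\mathsf a_{12}S^*+\mathsf b_{21}S+\mathsf d_{11},\\
P(\mathbf S)_{22}&=\mathsf c_{11}S^*S+\mathsf a_{21}S+\mathsf b_{12}S^*+\mathsf d_{22},\\
P(\mathbf S)_{12}&=\mathsf c_{21}S^2+(\mathsf a_{11}+\mathsf b_{22})S+\mathsf d_{12},\\
P(\mathbf S)_{21}&=\mathsf c_{12}S^{*2}+(\mathsf a_{22}+\mathsf b_{11})S^*+\mathsf d_{21}.
\end{align*}
In case (C) we have $x'=x$ and $\mathsf c=0$. So in both cases Lemma \ref{lem:Z} and the compactness of $K$ show that all the displayed scalar coefficients are $O(\delta)$. In particular, $\mathsf c$ and $\mathsf d$ are $O(\delta)$. By \eqref{eq:coeff}, so are $x_{12}$, $\tilde x_{12}$ and $w(x)+w(\tilde x)$. Finally,
\[
\tr\mathsf d=\langle\omega_1,x-\tilde x\rangle+O(\delta)=w_1\big(w(x)-w(\tilde x)\big)+O(\delta).
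\]
Thus $w_1w(x)$ and $w_1w(\tilde x)$ are $O(\delta)$. Since $|y|\le|x|+|\tilde x|$, the estimate follows.
\end{proof}

Write $\gamma_\eps(z)=G_T(z,\eps)_{12}$.

\begin{prop}\label{prop:lip}
Assume $K\cap Z=\emptyset$ and $0<\eps\le1$. On $K$, the first derivatives with respect to $\operatorname{Re}z$ and $\operatorname{Im}z$ of $\gamma_\eps$ are $O(1)$, and those of $\lambda_j$ are $O(N^3)$.
\end{prop}

\begin{proof}
The map $Jx=FxF^{-1}=2N^{-2}\langle x,F\rangle F-x$ is an orthogonal involution of $V$. For a horizontal unit vector $u'$,
\[
|w(Ju')|\le2w(F)/N=2w_1(1+r_1)/N\lesssim Nw_1.
\]
Hence $|\langle u',Jx\rangle|\lesssim|x_{12}|+Nw_1|x|$ for all $x\in V$. Proposition \ref{prop:coercive} now gives, for $y\in V^I$ and $\delta=\sqrt{Q(y)}$,
\begin{equation}\label{eq:four}
|\langle u',y_1\rangle|+|\langle u',Jy_{1'}\rangle|\lesssim\delta,\qquad
|\langle u',Jy_1\rangle|+|\langle u',y_{1'}\rangle|\lesssim N\delta.
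\end{equation}

Let $q$ move with a horizontal unit velocity $u$, and take $y_j=\sqrt{r_j}\,\dot\omega_j$. By \eqref{eq:linear}, \eqref{eq:four} and Proposition \ref{prop:size},
\[
\delta^2=\sum_j\sqrt{r_j}\,\langle y_j,u\rangle\lesssim N\delta.
\]
So $\delta\lesssim N$, and \eqref{eq:four} gives $|\dot\lambda_j|\lesssim N^3$. Moreover $\dot G_T=-N^{-2}J\dot F$, and $\dot F=\dot\omega_1+(\dot\omega_{1'}-u)/\theta$ by \eqref{eq:F}. Therefore
\[
|\langle u',\dot G_T\rangle|\lesssim N^{-2}\big(r_1^{-1/2}N\delta+r_{1'}^{-1/2}\delta+1\big)\lesssim1.\qedhere
\]
\end{proof}

\subsection{The main result.}

For $\eps=0$ the system \eqref{eq:system} can be written in scalar terms. Given $z,\lambda_j\in\C$ and $w_j>0$, put $a_j=\lambda_j-X_j$ and
\[
(f,s)=\begin{cases}(\lambda_1+\lambda_2-z,\ w_1+w_2)&\text{in case (S)},\\[2pt] \frac1{t-1}(t\lambda_1-z,\ tw_1)&\text{in case (C)}.\end{cases}
\]
Then \eqref{eq:system} says that $F_j(\omega_j)=(f,s)$ for $j\in I$, that is,
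\begin{equation}\label{eq:scalar}
\begin{aligned}
\tau\big(a_j(a_j^*a_j+w_j^2)^{-1}\big)&=\frac f{|f|^2+s^2},\\
w_j\,\tau\big((a_j^*a_j+w_j^2)^{-1}\big)&=\frac s{|f|^2+s^2}.
\end{aligned}
\end{equation}

\begin{thm}\label{thm:main}
Let $T=X_1+X_2$ or $T=tpX_1p$ be as in \S\ref{sub:v}, and assume that $T$ is not degenerate. Let $\Omega$ be the set of points $z$ outside the finite set $Z$ for which \eqref{eq:scalar} has a solution with all $w_j>0$. Then:

(i) $\Omega$ is open. On $\Omega$ the solution is unique and real-analytic in $z$.

(ii) With $dA$ denoting area measure,
\[
\mu_T=1_\Omega\,\rho\,dA+\sum_{z\in Z_0}\mu_T(\{z\})\,\delta_z,\qquad
\rho=\frac1\pi\,\frac{\partial}{\partial z}\,\frac f{|f|^2+s^2}.
\]
The function $1_\Omega\rho$ is locally bounded on $\C\setminus Z$.

(iii) $\Omega$ is not empty.

(iv) $\rho>0$ everywhere on $\Omega$.

In particular, the support of $\mu_T$ is the union of $\overline\Omega$ and the atoms.
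\end{thm}

\begin{proof}
(i) Take a solution at $(z,0)$ with $z\notin Z$. By Proposition \ref{prop:coercive} and the implicit function theorem, it extends real-analytically to a neighborhood of $(z,0)$ in $V$, with $w_j>0$. So $\Omega$ is open. For $\eps>0$ the extension is the solution of Proposition \ref{prop:sub}. The given solution is thus the limit of that one as $\eps\downarrow0$, and is unique.

\smallskip
(ii) Since $|\gamma_\eps|\le1/N$, Proposition \ref{prop:size} shows that the potentials $L_\eps$ of $T$ are locally Lipschitz off $Z_0$, uniformly in $\eps\le1$. So $L$ is finite off $Z_0$, and every atom of $\mu_T$ lies in $Z_0$. By Proposition \ref{prop:lip} and \eqref{eq:brown}, $\gamma_\eps$ converges locally uniformly on $\C\setminus Z$ to a locally Lipschitz function $\gamma$, and $\mu_T=\frac1\pi\partial_z\gamma\,dA$ there. On $\Omega$ we have $\gamma=f/(|f|^2+s^2)$ by (i).

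Put $g=\bar\gamma$. It remains to prove that $\partial_{\bar z}g=0$ almost everywhere outside $\Omega$. The differential of a Lipschitz function vanishes almost everywhere on its zero set, so we may work in the open set $U=\{z\notin Z:g(z)\ne0\}$.

On a compact subset of $U$, the number $N\le1/|\gamma_\eps|$ is bounded for small $\eps$. There the $\omega_j$ and $\|R_j\|_2$ are bounded and $r_j\asymp1$. By Proposition \ref{prop:lip} and the Arzel\`a--Ascoli theorem, there are $\eps_n\downarrow0$ such that $\lambda_j(\cdot,\eps_n)$ converges locally uniformly on $U$ to a locally Lipschitz function $\lambda_j$.

Let $z\in U\setminus\Omega$. Then $w_j(z,\eps_n)\to0$ for all $j$. Otherwise, by \eqref{eq:heights}, all the $w_j$ would stay away from $0$ along a subsequence, and a limit point would be a solution at $(z,0)$. It follows that $F\to(1/g(z),0)$, and \eqref{eq:F} becomes
\begin{equation}\label{eq:outside}
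z=\lambda_{1'}(z)+\theta\big(\lambda_1(z)-1/g(z)\big).
\end{equation}
Let $b_j(z)\in L^2(B_j)$ be a weak limit point of $(R_j)_{21}$. The diagonal entries of $(\omega_j-\X_j)R_j=R_j(\omega_j-\X_j)=1$ show that $b_j(z)$ is a two-sided inverse of $\lambda_j(z)-X_j$. Also $\tau(b_j(z))=g(z)$. For $z,z'\in U\setminus\Omega$ we obtain, in $L^1$,
\begin{equation}\label{eq:resolvent}
b_j(z')-b_j(z)=-\big(\lambda_j(z')-\lambda_j(z)\big)\,b_j(z)b_j(z').
\end{equation}
The same identity shows that a two-sided inverse in $L^2$ is unique. So $b_j(z)$ is the weak limit of the whole sequence. Being locally bounded in $L^2$, the function $b_j$ is also weakly continuous on $U\setminus\Omega$.

Almost every $z\in U\setminus\Omega$ is a density point of this set at which $g$ and the $\lambda_j$ are differentiable. At such a point, taking traces in \eqref{eq:resolvent} gives
\begin{equation}\label{eq:dg}
dg=\kappa_j\,d\lambda_j,\qquad\kappa_j=-\tau(b_j(z)^2)\in\C.
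\end{equation}
If some $\kappa_j$ is zero, then $dg=0$. If not, \eqref{eq:outside} gives
\[
dz=(\kappa_{1'}^{-1}+\theta\kappa_1^{-1}+\theta g^{-2})\,dg.
\]
In both cases $dg$ is a complex multiple of $dz$, as required.

\smallskip
(iii) Suppose $\Omega=\emptyset$. By (ii), $\mu_T$ has finite support. So $g(z)=\int(z-\zeta)^{-1}d\mu_T(\zeta)$ is a non-constant rational function, and $U$ has finite complement. By \eqref{eq:dg}, $\partial_{\bar z}\lambda_j=0$ almost everywhere, so $\lambda_j$ is holomorphic on $U$. By \eqref{eq:resolvent}, $\tau(hb_j(z))$ is holomorphic for each $h\in B_j$. As $b_j$ is locally bounded in $L^2$, it is holomorphic with values in $L^2$.

The vector $\chi_j=b_j/g-1$ is the weak limit of $(\xi_j)_{22}$, whose squared norm in $L^2(B_j)$ is at most $2r_j$. Thus the holomorphic function $\chi_1\otimes\chi_{1'}$ on $U$ is bounded in norm by $2/\theta$. It tends to $0$ at infinity by Proposition \ref{prop:sub}. Its singularities are removable, and it vanishes by Liouville's theorem. Then some $b_j(z)$ is scalar, and hence so is $X_j$, a contradiction.

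\smallskip
(iv) Suppose $\rho(z_0)=0$ with $z_0\in\Omega$. For $\eps>0$ write $\mathcal R=R_T(z_0,\eps)$. By \eqref{eq:R}, $\mathcal R_{11}\ge0\ge\mathcal R_{22}$, so the form
\[
[y,y']=-\tau_T(y^*\mathcal R_{11}y'\mathcal R_{22})
\]
is positive semidefinite. We have $[1,1]=\partial_z\gamma_\eps(z_0)\to\pi\rho(z_0)=0$ as $\eps\downarrow0$.

Fix $j$ and $h\in B_j$, and put $\hat h=v^*hv$. Replacing $X_j$ by $X_j+\alpha h$, for small $\alpha\in\C$, replaces $T$ by $T+\alpha\hat h$. By Proposition \ref{prop:sub} and \eqref{eq:traces},
\[
\Phi(z,\eps,\alpha):=\tau_T\big(\hat h^*R_{T+\alpha\hat h}(z,\eps)_{12}\big)=C_0\,\tau\big(h^*(R_j)_{12}\big),
\]
where $R_j$ refers to the perturbed system. The argument of (i), with $\alpha$ as an extra parameter, extends the right side real-analytically to a neighborhood of $(z_0,0,0)$. At $(z_0,\eps,0)$ we have $\partial_z\Phi=[\hat h,1]$ and $\partial_\alpha\Phi=-[\hat h,\hat h]$. So $[\hat h,\hat h]$ stays bounded, and the Cauchy--Schwarz inequality gives $\partial_z\Phi(z_0,0,0)=0$. Since $h$ was arbitrary,
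\[
(R_jx^jR_j)_{12}=0,\qquad\text{where }x^j=\partial_z\omega_j(z_0,0).
\]
The $x^j$ are complex matrices of trace zero, and \eqref{eq:system} gives
\begin{equation}\label{eq:complexLinear}
x^{j'}=e_{12}+\theta\phi_j(x^j).
\end{equation}

Drop the index $j$ for a moment. By \eqref{eq:R}, the first row of $R$ is $D\,(w\ \ a)$ and its second column is $\binom a{-w}D'$. Hence
\begin{equation}\label{eq:quadratic}
(w\ \ a)\,x\binom a{-w}=x_{21}a^2+2wx_{11}a-w^2x_{12}=0.
\end{equation}
If $x^j_{21}=0$, then $x^j=0$ because $X_j$ is non-scalar. But then $x^{j'}=e_{12}$, which violates \eqref{eq:quadratic}. So $x^j_{21}\ne0$ for each $j$, and $(X_j-c_j)^2$ is scalar for
\[
c_j=\lambda_j+w_jx^j_{11}/x^j_{21}.
\]

Formula \eqref{eq:R} also gives
\[
wR+e_{22}=\binom w{a^*}D\,(w\ \ a),\qquad e_{11}-wR=\binom a{-w}D'\,(a^*\ \ {-w}).
\]
Thus \eqref{eq:quadratic} implies $(wR+e_{22})x(e_{11}-wR)=0$. We apply $E$, multiply by $F$ on both sides and use \eqref{eq:onePlusXi}, to obtain
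\[
w^2(x+\phi(x))=w\,xe_{11}F-w\,Fe_{22}x+Fe_{22}xe_{11}F.
\]
As $F=(f,(1+r)w)$, the first column of this identity reads
\[
\phi(x)_{21}=-r^2x_{21},\qquad\phi(x)_{11}=r\,(x_{11}+fx_{21}/w).
\]
In case (C), \eqref{eq:complexLinear} now gives $x_{21}=-\theta r^2x_{21}$, which is impossible. In case (S), \eqref{eq:complexLinear} and $w_2=r_1w_1$ give
\[
w_2x^{1'}_{11}/x^{1'}_{21}=-w_1x^1_{11}/x^1_{21}-f.
\]
Hence $c_1+c_2=\lambda_1+\lambda_2-f=z_0$. So $z_0\in Z_2$, contrary to $z_0\in\Omega$.
\end{proof}

\begin{rem}
(i) Let $x,y$ be free, self-adjoint and non-scalar, with at least three points in the spectrum of one of them. For $T=x+iy$ the sets $Z_1$ and $Z_2$ are empty. If no atom of $x$ and atom of $y$ have total mass at least $1$, then $\mu_{x+iy}$ has a bounded density. (ii) The $X_j$ may be quasinilpotent. Even then, the spectrum of $T$ has non-empty interior. In a II$_1$ factor, an operator whose Brown measure is not a point mass has a non-trivial hyperinvariant subspace \cite{HS}, so this holds for every non-degenerate $T$.
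\end{rem}

\section{A converse.}

It remains to see whether any of the degenerate cases could have been included in Theorem \ref{thm:main}. None of them can.

\begin{thm}
Let $T=X_1+X_2$ or $T=tpX_1p$ be as in \S\ref{sub:v}. The following are equivalent: (a) $T$ is degenerate; (b) the spectrum of $T$ has zero area; (c) $\mu_T$ is singular with respect to area measure.
\end{thm}

\begin{proof}
Assume (a). If the $X_j$ are normal with spectra on parallel lines, then $X_j=c_j+\alpha Y_j$ with $Y_j$ self-adjoint and $\alpha\in\C$ independent of $j$. Then $T$ has the same form, and its spectrum lies on a line. This covers case (C).

Otherwise $X_j=c_j+\alpha_jU_j$ with self-adjoint unitaries $U_j$, and
\[
(T-c_1-c_2)^2=\alpha_1^2+\alpha_2^2+\alpha_1\alpha_2(U_1U_2+U_2U_1).
\]
The spectrum of the right side lies in a segment. The spectrum of $T$ is therefore contained in the preimage of a segment under a quadratic polynomial. This proves (b).

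Since $\mu_T$ is supported on the spectrum, (b) implies (c). Finally, if $T$ is not degenerate, Theorem \ref{thm:main} shows that $\mu_T$ has a strictly positive density on a non-empty open set, so (c) fails.
\end{proof}

\end{document}
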